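\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{{\rm e}}
\newcommand{\1}{{\bf 1}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\df}{\mathop{}\!\mathrm{d}}
\renewcommand{\bar}{\overline}
\renewcommand{\hat}{\widehat}
\renewcommand{\mod}[1]{\ ({\rm mod\ }#1)}
\newcommand{\ssum}[1]{\sum_{\substack{#1}}}
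\DeclareMathOperator{\supp}{supp}

\title[A short proof of a one-level density estimate]{A short proof of the
one-level density estimate for Dirichlet $L$-functions with extended support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Drappeau, Pratt and Radziwi\l\l{} computed, unconditionally, the one-level
density of the primitive Dirichlet $L$-functions of conductor about $Q$, for
Fourier support in $(-2-\frac{50}{1093},2+\frac{50}{1093})$. We give a short
proof of their theorem, valid in the larger range $(-2-\frac16,2+\frac16)$.
It needs neither the large sieve for characters, nor automorphic forms with
nebentypus, nor the Kim--Sarnak bound. The only estimates quoted are Weil's
bound and the classical quintilinear bound of Deshouillers and Iwaniec.
\end{abstract}

\maketitle

\section{Introduction}

Montgomery's work on pair correlation \cite{Mon73} led to the belief that
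zeros of $L$-functions are spaced like eigenvalues of random matrices. Katz and
Sarnak \cite{KS99} made a corresponding prediction for the zeros near the
central point, as the $L$-function varies in a family. The simplest statistic
on which to test it is the one-level density. Following Iwaniec, Luo and Sarnak
\cite{ILS00}, this has been computed for many families, under a restriction on
the support of the Fourier transform of the test function $\phi$.

For primitive Dirichlet characters, orthogonality is enough to confirm the
prediction when $\supp\hat\phi\subset(-2,2)$; see Hughes and Rudnick
\cite{HR03}. Fiorilli and Miller \cite{FM15} went further by assuming
conjectures on primes in progressions that are not known to follow from the
Generalized Riemann Hypothesis (GRH). Drappeau, Pratt and Radziwi\l\l{}
\cite[Theorem~1]{DPR23} then reached
$(-2-\frac{50}{1093},2+\frac{50}{1093})$ with no hypothesis, on average over
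the conductor. Theirs is the only proof known to us. We give a shorter one,
which starts from weaker input and also yields a wider support.

\begin{theorem}\label{th:main}
Let $\Phi$ be smooth and supported in $[\frac12,3]$, and let $\phi$ be a
Schwartz function with $\supp\hat\phi\subset(-\frac{13}6,\frac{13}6)$. Denote
the non-trivial zeros of $L(s,\chi)$ by $\frac12+i\gamma_\chi$, with
$\gamma_\chi\in\C$. Then, as $Q\to\infty$,
\[
\sum_q\Phi\Big(\frac qQ\Big)\ssum{\chi\mod q\\ \textup{primitive}}
\sum_{\gamma_\chi}\phi\Big(\frac{\log Q}{2\pi}\gamma_\chi\Big)
=\hat\phi(0)\sum_q\Phi\Big(\frac qQ\Big)
\ssum{\chi\mod q\\ \textup{primitive}}1+O\Big(\frac{Q^2}{\log Q}\Big).
\]
\end{theorem}

\begin{remark*}
The test functions are those used in \cite{DPR23}: $\hat\phi$ is smooth and
compactly supported, and $\phi$ is extended to an entire function. Since
$\frac16>\frac{50}{1093}$, Theorem~\ref{th:main} contains
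\cite[Theorem~1]{DPR23}.
\end{remark*}

We keep the general plan of \cite{DPR23}, which goes back to Linnik
\cite{Lin63}, Fouvry \cite{Fou85} and Bombieri--Friedlander--Iwaniec
\cite{BFI86}. The explicit formula leads to primes in progressions, these are
decomposed into multilinear sums, and the latter are bounded by means of
Kloosterman sums. Two changes remove most of the work.

The first concerns the Type II sums. After the Cauchy--Schwarz inequality, the
two copies of the short variable may have a common factor, and then the bound
of Deshouillers and Iwaniec \cite[Theorem~12]{DI82} does not apply. In
\cite{Fou85,BFI86} this is avoided by a preliminary sieve, which cannot give
the power saving needed here. In \cite{DPR23} it is overcome with Drappeau's
extension of that bound to congruence classes \cite{Dra17}, whose spectral
proof is reworked to bring in the Kim--Sarnak exponent. We arrange instead that
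the short variable is \emph{either a prime or smaller than $Q^{1/3}$}. Distinct
primes are coprime, so in the first case the original bound applies. In the
second case Weil's bound is strong enough, and it is indifferent to common
factors.

The second change is that we never break up the M\"obius sum which detects
primitive characters. It makes every zero frequency negligible
(Lemma~\ref{lem:mean}). There is then no need to subtract the characters of
small conductor, to evaluate and compare three dispersion sums, or to use the
large sieve.

The individual devices have precedents. Using Weil's bound for very short
variables is Linnik's idea \cite{Lin63}. Bilinear forms with a prime variable
appear in Duke, Friedlander and Iwaniec \cite{DFI95}. Linnik's identity is
combined with a factorization of friable integers by Drappeau and Topacogullari
\cite{DT19}, and Topacogullari \cite{Top18} treats Type II sums as additive
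divisor problems. Cancellation coming from primitivity is exploited in
\cite{CIS11} and in \cite[\S2.4]{DPR23}. Spectral theory still enters our
proof, but only through \cite[Theorem~12]{DI82}, which \cite{DPR23} also quotes
for its Type $d_2$ sums.

The wider support improves the proportion $0.51118$ of
\cite[Corollary~2]{DPR23}, by the argument given there. Take $\phi=\hat u^2$,
with $u$ real, even, smooth, of integral $1$ and supported in
$(-\frac{13}{12},\frac{13}{12})$. Then $\phi\geq0$ on $\R$, $\phi(0)=1$, and
$\hat\phi(0)=\int u^2$ can be made arbitrarily close to $\frac6{13}$. On GRH
the sum over $\gamma_\chi$ is non-negative, and it is at least $1$ if
$L(\frac12,\chi)=0$. Letting $\Phi$ approach $\1_{[1/2,1]}$ gives the
following.

\begin{corollary}
On GRH, $L(\frac12,\chi)\neq0$ for a proportion at least $\frac7{13}-o(1)$ of
the primitive characters with conductor in $[Q/2,Q]$.
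\end{corollary}

\subsection*{Notations}

We write $\e(t)=e^{2\pi it}$ and $\hat\phi(u)=\int\phi(t)\e(-ut)\df t$, and
$n\sim N$ stands for $N<n\leq2N$. The least and greatest prime factors of $n$
are $P^-(n)$ and $P^+(n)$, with $P^+(1)=1$. Throughout, $Q$ is large and all
parameters are at most $Q^{O(1)}$. The number $\eps>0$ is arbitrarily small and
may change from line to line. Implied constants may depend on $\eps$, $\Phi$,
$\phi$ and the number $\eta$ introduced below.

A smooth function $G$ on $(0,\infty)^k$ is \emph{flat} if
$t^\nu\partial^\nu G(t)\ll_\nu1$ for every multi-index $\nu\geq0$, uniformly in
any parameters on which $G$ depends. Flatness is preserved by products, by
rescaling a variable, by substituting a monomial for a variable, and by the
substitution $t\mapsto1+t$.

We fix a smooth $V$ supported in $[\frac12,2]$ with
$\sum_{i\in\Z}V(t/2^i)=1$ for $t>0$. Note that $V(n)=\1_{n=1}$ for $n\in\N$.

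\section{Proof of Theorem~\ref{th:main}}

\subsection{Two estimates for a weight on the moduli}

By linearity we may take $\Phi$ real. Put
\[
\Psi(t)=t\sum_{v\geq1}\mu(v)\Phi(vt),\qquad
K_b(n)=\ssum{w\mid n-1\\ b\mid w}\Psi\Big(\frac wQ\Big)\quad(n\geq2),
\]
and $K_b(1)=0$. The function $\Psi$ vanishes for $t>3$. It is flat, because
$t^j\Psi^{(j)}(t)\ll_j\sum_{v\asymp1/t}1/v\ll1$. Its only other property that
we use is the following.

\begin{lemma}\label{lem:mean}
Let $k\in\N$, and let $\rho:\N\to\C$ be bounded and satisfy $\rho(pw)=\rho(w)$
for all $w$ and all primes $p\nmid k$. Then
\[
\sum_w\Psi\Big(\frac wQ\Big)\frac{\rho(w)}w\ll\|\rho\|_\infty Q^{-1+\eps}.
\]
\end{lemma}

\begin{proof}
The sum equals $Q^{-1}\sum_q\Phi(q/Q)\sum_{v\mid q}\mu(v)\rho(q/v)$. If $q$ has
a prime factor $p\nmid k$, the terms $v$ and $pv$ with $p\nmid v$ cancel in
pairs. The number of other $q\leq3Q$ is at most
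$(3Q)^\eps\prod_{p\mid k}(1-p^{-\eps})^{-1}\ll(kQ)^\eps$, and for each of them
the inner sum is at most $\tau(q)\|\rho\|_\infty$ in modulus.
\end{proof}

The main estimate is the next one. It is proved in Section~\ref{se:primes}.

\begin{proposition}\label{prop:primes}
Fix $0<\eta\leq\frac1{200}$. Let $1\leq X\leq Q^{13/6-4\eta}$ and $b\in\N$, and
let $f$ be flat and supported in $[\frac12,2]$. Then
\[
\sum_{n\geq2}\frac{\Lambda(n)}{\log n}f\Big(\frac nX\Big)K_b(n)
\ll Q^{1-\eta+\eps}\sqrt X.
\]
\end{proposition}

\subsection{Explicit formula}

For $\chi$ primitive of conductor $q\asymp Q$, the explicit formula
\cite[Theorem~5.12]{IK04} reads
\begin{align*}
\sum_{\gamma_\chi}\phi\Big(\frac{\log Q}{2\pi}\gamma_\chi\Big)
={}&\hat\phi(0)+O\Big(\frac1{\log Q}\Big)\\
&-\frac1{\log Q}\sum_n\frac{\Lambda(n)}{\sqrt n}
\Big(\chi(n)\hat\phi\Big(\frac{\log n}{\log Q}\Big)
+\bar\chi(n)\hat\phi\Big(-\frac{\log n}{\log Q}\Big)\Big).
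\end{align*}
Set $\psi(u)=u(\hat\phi(u)+\hat\phi(-u))$, and choose $\eta\leq\frac1{200}$ so
small that $\psi(u)=0$ for $u\geq\frac{13}6-5\eta$. The family is closed under
conjugation, so Theorem~\ref{th:main} follows from the bound
\begin{equation}\label{eq:goal}
S_\phi:=\sum_{n\geq2}\frac{\Lambda(n)}{\sqrt n\log n}
\psi\Big(\frac{\log n}{\log Q}\Big)\sum_q\Phi\Big(\frac qQ\Big)
\ssum{\chi\mod q\\ \text{primitive}}\chi(n)\ll Q^{2-\eta+\eps}.
\end{equation}

\subsection{Orthogonality and dyadic decomposition}

When $(n,q)=1$ we have
\[
\ssum{\chi\mod q\\ \text{primitive}}\chi(n)
=\sum_{w\mid(q,n-1)}\vphi(w)\mu(q/w).
\]
We use the right-hand side in \eqref{eq:goal} even when $n=p^\nu$ and
$p\mid q$. In that case $pw\mid q$, so each $w\mid n-1$ occurs for at most
$3Q/(pw)$ values of $q$. The total error is therefore
$\ll Q\sum_{p,\nu}\tau(p^\nu-1)p^{-1-\nu/2}\ll Q$. The sum over $q$ becomes
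\[
Q\sum_{w\mid n-1}\frac{\vphi(w)}w\Psi\Big(\frac wQ\Big)
=Q\sum_{b\leq3Q}\frac{\mu(b)}bK_b(n).
\]
Let $X$ run over the powers of $2$ in $[1,Q^{13/6-4\eta}]$. The functions
$f_X(t)=t^{-1/2}V(t)\psi(\log(Xt)/\log Q)$ are flat, and
\[
S_\phi=Q\sum_{b\leq3Q}\frac{\mu(b)}b\sum_X\frac1{\sqrt X}
\sum_{n\geq2}\frac{\Lambda(n)}{\log n}f_X\Big(\frac nX\Big)K_b(n)+O(Q).
\]
Proposition~\ref{prop:primes} now gives \eqref{eq:goal}, and hence
Theorem~\ref{th:main}.

\section{Exponential sum estimates}

We quote two results. The first is Weil's bound
$|S(m,n;k)|\leq\tau(k)(m,n,k)^{1/2}k^{1/2}$ for Kloosterman sums
\cite[Corollary~11.12]{IK04}. By completion, and since $|S(n,0;k)|\leq(n,k)$,
it gives the familiar estimate
\begin{equation}\label{eq:weil}
\ssum{d\leq t\\ (d,k)=1}\e\Big(\frac{n\bar d}k\Big)
\ll k^{1/2+\eps}+\frac{(n,k)\,t}k.
\end{equation}
The second is \cite[Theorem~12]{DI82}, with its last term corrected as in
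\cite[\S2]{BFI19}. Let $C,D,N,R,S\geq\frac12$, and let $W(c,d,r,s)$ be flat and
supported in $c\asymp C$, $d\asymp D$. Then, for any complex numbers
$B_{n,r,s}$,
\begin{equation}\label{eq:DI}
\ssum{r\sim R,\ s\sim S\\ 0<n\leq N}B_{n,r,s}
\ssum{c,d\\ (rd,sc)=1}W(c,d,r,s)\,\e\Big(n\frac{\bar{rd}}{sc}\Big)
\ll(CDNRS)^\eps\,\cI\,\|B\|_2,
\end{equation}
where
\[
\cI^2=CS(RS+N)(C+DR)+C^2DS\sqrt{(RS+N)R}+D^2NR.
\]
(In \cite{BFI19} the weight depends only on $c$ and $d$. A flat dependence on
$r$ and $s$ is moved into $B_{n,r,s}$ by Mellin inversion.)

We apply both results to the error in counting solutions of
$dx\equiv a\mod k$,
\[
E(G;a,k)=\ssum{d\geq1\\ (d,k)=1}\bigg(\ssum{x\geq1\\ dx\equiv a\mod k}G(d,x)
-\frac1k\int_0^\infty G(d,x)\df x\bigg).
\]
Here $G$ is flat and supported in the region
\begin{equation}\label{eq:region}
d\leq D,\qquad x\geq\tfrac12,\qquad dx\leq Y.
\end{equation}
The bounds below increase with $D$ and $Y$. By a dyadic partition into
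$O(\log^2Q)$ pieces, we may thus assume in proving them that $G$ is supported
in $d\asymp D$, $x\asymp Z$, where $D\geq1$ and $DZ\ll Y$. We apply Poisson
summation in $x$ and put $x=k\xi$ in the Fourier integral. The zero frequency
is the subtracted term, and the high frequencies are negligible by partial
integration. For $H\asymp k/Z$ and any fixed $A$, this leaves
\begin{equation}\label{eq:poisson}
E(G;a,k)=\int_{\xi\asymp1/H}\sum_{0<|h|\leq HQ^\eps}\e(-h\xi)
\sum_{(d,k)=1}G(d,k\xi)\,\e\Big(\frac{ha\bar d}k\Big)\df\xi+O(Q^{-A}).
\end{equation}

\begin{lemma}\label{lem:weil}
If $G$ is flat and supported in \eqref{eq:region}, then for any integer $a$,
\[
E(G;a,k)\ll Q^\eps\big(k^{1/2}+(a,k)D/k\big).
\]
\end{lemma}

\begin{proof}
Bound the sum over $d$ in \eqref{eq:poisson} by \eqref{eq:weil} and partial
summation. Then use $\sum_{1\leq h\leq t}(ha,k)\leq(a,k)\tau(k)t$.
\end{proof}

\begin{lemma}\label{lem:DI}
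Let $R,S\geq\frac12$, and let $\cA$ be a set of pairs of coprime integers
$r\sim R$, $s\sim S$. To each pair attach an integer $\Delta=\Delta(r,s)$ with
$0<|\Delta|\leq2S$. Let $G_{c,r,s}(d,x)$ be flat in all five variables, and
vanish unless $c\leq C$ and \eqref{eq:region} holds. Then, with
$P=RY+S(C^2+D^2)$,
\[
\sum_{(r,s)\in\cA}\Big|\sum_{(c,r)=1}E(G_{c,r,s};\Delta\bar r,sc)\Big|
\ll Q^\eps\Big(|\cA|\,P\,\big(RS+C\sqrt S\big)\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
After one more dyadic partition we may assume $c\asymp C$ with $C\geq1$. We use
\eqref{eq:poisson} with $k=sc$ and $H=CS/Z$. The sum over $h$ is empty unless
$Z\leq CSQ^\eps$, so we assume this. Replace the absolute values by unimodular
factors $\omega_{r,s}$. For fixed $\xi$, the terms with $h\Delta>0$ form a sum
of the shape \eqref{eq:DI}, with
\[
W=G_{c,r,s}(d,sc\xi),\qquad B_{h\Delta,r,s}=\omega_{r,s}\e(-h\xi),\qquad
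N=2SHQ^\eps,
\]
and all other $B_{n,r,s}$ equal to zero. The terms with $h\Delta<0$ take the
same shape after conjugation. Since $\|B\|_2^2\leq|\cA|HQ^\eps$ and $\xi$
ranges over an interval of length $O(1/H)$, our sum is
$\ll Q^\eps(|\cA|\,\cI^2/H)^{1/2}$.

Put $U=Z(R+H)=RZ+CS$. Then
\[
\cI^2/H\ll Q^\eps\Big(SU(C+DR)+C\sqrt S\,(RDZ\cdot DU)^{1/2}+RSD^2\Big).
\]
We have $RDZ\leq DU\ll P$, and $Z\leq CSQ^\eps$ gives
$CU\ll Q^\eps RSC^2\leq Q^\eps RP$. Hence
$\cI^2/H\ll Q^\eps P(RS+C\sqrt S)$.
\end{proof}

\section{Sums over primes: Proof of Proposition~\ref{prop:primes}}
\label{se:primes}

We may take $f$ real. Write
\[
F(n)=f(n/X)K_b(n),\qquad y=Q^{1/6-2\eta},\qquad z=Q^{13/24},
\]
so that
\begin{equation}\label{eq:sizes}
X\leq yQ^{2-2\eta},\qquad 2X\leq z^4,\qquad y^2X\leq Q^{5/2-8\eta}.
\end{equation}
We have $F(n)\ll Q^\eps$, and $F$ is supported on the integers $1<n\leq2X$ with
$n\equiv1\mod b$. The sum in Proposition~\ref{prop:primes} is therefore
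$\ll Q^\eps X/b$. This is enough unless $b\leq Q^{\eta-1}\sqrt X$, so we assume
from now on that
\begin{equation}\label{eq:bX}
b\leq Q^{1/12},\qquad X\geq Q^{2-2\eta}.
\end{equation}

\subsection{Combinatorial identity}

A \emph{Type $d_2$ sum} is an expression
\[
T_2=\sum_{r\sim R}\Big|\sum_{d,x}V\Big(\frac dD\Big)V\Big(\frac xZ\Big)
F(rdx)\Big|,\qquad \tfrac12\leq R\leq Q^{5/6},\quad1\leq D\leq Z.
\]
A \emph{Type II sum} is an expression
\[
T_{\rm II}=\Big|\sum_m\sum_{n\sim N}\alpha_m\beta_nF(mn)\Big|,
\qquad|\alpha_m|,|\beta_n|\leq1,
\]
in which either
\begin{enumerate}
\item[(i)] $y\leq N\leq y^2$, or
\item[(ii)] $y\leq N\leq z$ and $\beta$ is supported on primes.
\end{enumerate}

\begin{lemma}\label{lem:comb}
With suprema taken over all sums of these two types,
\[
\sum_{n\geq2}\frac{\Lambda(n)}{\log n}F(n)
\ll Q^\eps\big(\sup T_2+\sup T_{\rm II}+Xy^{-1/2}+z\big).
\]
\end{lemma}

\begin{proof}
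Following Linnik, we expand the logarithm of
$\zeta_z(s)=\prod_{p>z}(1-p^{-s})^{-1}$ in powers of $\zeta_z-1$. The fourth
and higher powers have no coefficients of index $n\leq z^4$. For $1<n\leq2X$,
the Dirichlet series
\[
\log\zeta_z\qquad\text{and}\qquad
3\zeta_z-\tfrac32\zeta_z^2+\tfrac13\zeta_z^3
\]
therefore have the same $n$-th coefficient. This coefficient is
$\Lambda(n)/\log n$, except at the $O(z\log X)$ powers of primes $p\leq z$. Now
$\zeta_z(s)^j=\zeta(s)^j\sum_\ell\lambda(\ell)\ell^{-s}$, where
$\lambda=\lambda_j$ is multiplicative, bounded by $\tau_3$ and supported on
$P^+(\ell)\leq z$. It remains to bound
\[
\sum_{\ell,k}\lambda(\ell)\tau_j(k)F(\ell k)\qquad(j=1,2,3).
\]

\emph{The terms $\ell\leq y$.} Write $k=n_1n_2n_3$ and insert weights
$V(n_i/N_i)$, where $N_i$ runs over $1,2,4,\dots$ for $i\leq j$, and $N_i=1$
for $i>j$. In each of the $O(\log^3Q)$ resulting sums, relabel so that
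$N_1\geq N_2\geq N_3$. Then $r=\ell n_3$ satisfies
$r^3\ll\ell^2\cdot\ell k\ll y^2X$, so $r\leq Q^{5/6}$ by \eqref{eq:sizes}.
Taking $d=n_2$, $x=n_1$ and splitting $r$ dyadically, we get a contribution
$\ll Q^\eps\sup T_2$.

\emph{The terms $\ell>y$.} Write $\ell=p_1^{\nu_1}p_2^{\nu_2}\cdots$ with
$z\geq p_1>p_2>\cdots$, and let $n=p_1^{\nu_1}\cdots p_i^{\nu_i}$ be the first
partial product that exceeds $y$. Let $\cN$ be the set of integers $n$ which
arise in this way. Then $\ell=n\ell'$ gives a bijection with the pairs
$(n,\ell')$ such that $n\in\cN$ and $P^+(\ell')<P^-(n)$, and
$\lambda(\ell)=\lambda(n)\lambda(\ell')$. There are three kinds of $n\in\cN$.
\begin{itemize}
\item If $p_i^{\nu_i}\leq y$, then $y<n\leq y^2$.
\item If $p_i^{\nu_i}>y$ and $\nu_i=1$, then $p_1>y$. So $i=1$, and $n$ is a
prime in $(y,z]$.
\item If $p_i^{\nu_i}>y$ and $\nu_i\geq2$, then $\ell k$ is divisible by a
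proper prime power exceeding $y$. Only $O(Xy^{-1/2})$ integers up to $2X$ have
this property, so these terms contribute $\ll Q^\eps Xy^{-1/2}$.
\end{itemize}
For the first two kinds we separate $n$ from $\ell'$ by the identity
\[
\1_{P^+(\ell')<P^-(n)}=\int_0^1\e\big(\theta P^-(n)\big)\,
\e\big(-\theta P^+(\ell')\big)\sum_{1\leq u\leq z}\e(-u\theta)\df\theta,
\]
in which the sum over $u$ has $L^1$-norm $O(\log z)$. Setting $m=\ell'k$ and
splitting $n$ into ranges $n\sim y,2y,4y,\dots$, we obtain Type II sums of kind
(i) and (ii) respectively, up to a factor $O(Q^\eps)$ in the coefficients.
\end{proof}

\subsection{Type $d_2$ sums}

The sum $T_2$ vanishes unless $RDZ\asymp X$, and only those $r$ coprime to $b$
contribute. Open $K_b(rdx)$, write its modulus as $w=bc$, and put
\[
G(d,x)=\Psi\Big(\frac{bc}Q\Big)V\Big(\frac dD\Big)V\Big(\frac xZ\Big)
f\Big(\frac{rdx}X\Big).
\]
The sum over $d$ and $x$ in $T_2$ is then exactly
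\[
\sum_{(c,r)=1}E(G;\bar r,bc)
+\sum_dV\Big(\frac dD\Big)\int V\Big(\frac xZ\Big)f\Big(\frac{rdx}X\Big)\df x
\ssum{b\mid w\\ (w,rd)=1}\frac{\Psi(w/Q)}w.
\]
By Lemma~\ref{lem:mean} with $k=brd$, the second term contributes
$\ll XQ^{-1+\eps}\ll Q^{1/12+\eps}\sqrt X$ to $T_2$.

To the first term we apply Lemma~\ref{lem:DI}, with the single value $s=b$ and
with $S=b/2$, $\Delta=1$, $C=3Q/b$ and $Y=4DZ$. From $D^2\leq DZ\ll X$ and
\eqref{eq:bX} we get
\[
|\cA|\ll Q^{5/6},\qquad P\ll X+Q^2+bD^2\ll Q^{1/12}X,\qquad
RS+C\sqrt S\ll Q.
\]
The product of these three bounds is $Q^{23/12}X$. This proves the next lemma.

\begin{lemma}\label{lem:T2}
Every Type $d_2$ sum satisfies $T_2\ll Q^{23/24+\eps}\sqrt X$.
\end{lemma}

\subsection{Type II sums}

In $T_{\rm II}$ we have $m\leq2X/N$. The Cauchy--Schwarz inequality gives
$T_{\rm II}^2\leq(2X/N)\cD$, where
\[
\cD=\sum_{r,s\sim N}|\beta_r\beta_s\,\cC(r,s)|,\qquad
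\cC(r,s)=\sum_mF(mr)F(ms).
\]
We shall prove that
\begin{equation}\label{eq:D}
\cD\ll NQ^{2-2\eta+\eps}.
\end{equation}
The terms $r=s$ contribute $\ll Q^\eps X$. This is within \eqref{eq:D}, by
\eqref{eq:sizes} and $N\geq y$. Suppose now that $r\neq s$.

\subsubsection{Switching to the complementary divisor}

Opening the two factors $K_b$, we have
\[
\cC(r,s)=\ssum{b\mid w_1\\ b\mid w_2}\Psi\Big(\frac{w_1}Q\Big)
\Psi\Big(\frac{w_2}Q\Big)\ssum{mr\equiv1\mod{w_1}\\ ms\equiv1\mod{w_2}}
f\Big(\frac{mr}X\Big)f\Big(\frac{ms}X\Big).
\]
Put $g=(w_1,w_2)$, $w_1=gc$ and $w_2=gd$. The pairs $w_1,w_2$ for which the
congruences are soluble correspond exactly to the triples $g,c,d$ with
$(c,r)=1$, $(d,sc)=1$ and
\begin{equation}\label{eq:g}
b\mid g,\qquad g\mid s-r,\qquad(g,rs)=1.
\end{equation}
Let $r^*$ be an inverse of $r$ modulo $gc$, and write $ms=1+gdx$. An integer
$x$ comes from an integer $m\equiv r^*\mod{gc}$ if and only if
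$1+gdx\equiv sr^*\mod{sgc}$, that is,
\[
dx\equiv a\mod{sc},\qquad a:=\frac{sr^*-1}g.
\]
Here $a$ is an integer, since $s\equiv r\mod g$, and it does not depend on $d$.
From $rr^*\equiv1\mod{gc}$ we obtain
\begin{equation}\label{eq:a}
ra\equiv\Delta\mod{sc},\qquad\Delta:=\frac{s-r}g,\qquad0<|\Delta|\leq N.
\end{equation}
In the new variables the weight is
\[
G(d,x)=\Psi\Big(\frac{gc}Q\Big)\Psi\Big(\frac{gd}Q\Big)
f\Big(\frac rs\cdot\frac{1+gdx}X\Big)f\Big(\frac{1+gdx}X\Big).
\]
It is flat in $c,d,x,r,s$. On its support we have $c,d\leq3Q/g$, $dx\leq2X/g$
and $x\geq(X/2-1)/(3Q)\geq1$. Therefore
\[
\cC(r,s)=\cM(r,s)+\cR(r,s),\qquad
\cR(r,s)=\sum_g\sum_{(c,r)=1}E(G;a,sc),
\]
where $g$ is subject to \eqref{eq:g}, and $\cM(r,s)$ is the sum of
$(sc)^{-1}\int G(d,x)\df x$ over all the triples $g,c,d$.

\subsubsection{The zero frequency}

Substituting $ts=1+gdx$ in the integral gives
\[
\cM(r,s)=\int f\Big(\frac{tr}X\Big)f\Big(\frac{ts}X\Big)\df t
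\sum_{(w_2,s)=1}\frac{\Psi(w_2/Q)}{w_2}
\sum_{w_1}\frac{\Psi(w_1/Q)}{w_1}\rho(w_1).
\]
Here $\rho(w_1)=(w_1,w_2)$ if $(w_1,r)=1$ and $b\mid(w_1,w_2)\mid s-r$, and
$\rho(w_1)=0$ otherwise. Lemma~\ref{lem:mean} applies with $k=rw_2$ and
$\|\rho\|_\infty\leq N$. The integral is $\ll X/N$, so
$\cM(r,s)\ll XQ^{-1+\eps}$. As $N\leq z$ in both cases (i) and (ii), the
contribution to $\cD$ is $\ll NzXQ^{-1+\eps}\ll NQ^{41/24+\eps}$.

\subsubsection{The remainder in case \textup{(i)}}

By \eqref{eq:a}, $(a,sc)$ divides $\Delta$ and so is at most $N$.
Lemma~\ref{lem:weil} gives $E(G;a,sc)\ll Q^\eps((NQ)^{1/2}+Q/c)$. Summing over
$c\leq3Q$ and $g\mid s-r$, we find $\cR(r,s)\ll N^{1/2}Q^{3/2+\eps}$. Since
$N\leq y^2$, the contribution to $\cD$ is
\[
\ll N^{5/2}Q^{3/2+\eps}\leq Ny^3Q^{3/2+\eps}=NQ^{2-6\eta+\eps}.
\]

\subsubsection{The remainder in case \textup{(ii)}}

Now $r$ and $s$ are distinct primes. Hence $(r,sc)=1$, and \eqref{eq:a} says
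that $a\equiv\Delta\bar r\mod{sc}$. For each $g\leq N$ we apply
Lemma~\ref{lem:DI} to the set $\cA$ of pairs of distinct primes $r,s\sim N$
satisfying \eqref{eq:g}, with $R=S=N$, $C=D=3Q/g$ and $Y=2X/g$. As
$N\leq z\leq Q^{2/3}$, we have
\[
|\cA|\ll N^2/g,\qquad P\ll NQ^{13/6}/g,\qquad RS+C\sqrt S\ll QN^{1/2}.
\]
The contribution to $\cD$ is thus
\[
\ll\sum_{g\leq N}\frac1g\,N^{7/4}Q^{19/12+\eps}
\ll Nz^{3/4}Q^{19/12+\eps}=NQ^{2-1/96+\eps}.
\]

\subsubsection{Conclusion}

Since $2\eta\leq\frac1{96}$, every contribution is within \eqref{eq:D}. We have
thus established the last estimate that we need.

\begin{lemma}\label{lem:TII}
Every Type II sum satisfies $T_{\rm II}\ll Q^{1-\eta+\eps}\sqrt X$.
\end{lemma}

\subsection{Proof of Proposition~\ref{prop:primes}}

Insert Lemmas~\ref{lem:T2} and~\ref{lem:TII} into Lemma~\ref{lem:comb}. The two
remaining terms are also small enough, because $z\leq Q^{1-\eta}$ and, by
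\eqref{eq:sizes}, $Xy^{-1/2}\leq Q^{1-\eta}\sqrt X$. \qed

\end{document}
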